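\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}
\usepackage[margin=2.93cm]{geometry}

\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\newtheorem{corollaryletter}[theoremletter]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\tb}{\operatorname{tb}}
\newcommand{\rot}{\operatorname{rot}}

\begin{document}
\title{On knotting and linking of Lagrangian disks in $\R^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every Lagrangian disk with Legendrian boundary in the standard symplectic $4$-ball is regular in the sense of Eliashberg, Ganatra and Lazarev, and that the same holds for links of such disks. We also show that the space of Lagrangian disk links with a given boundary is weakly homotopy equivalent to the space of symplectic disk links bounded by its transverse push-off. The proofs follow the exterior of a link, as a Liouville domain, while the link is deformed into a complex curve.
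\end{abstract}
\maketitle

\section{Introduction}

Let $B$ be the closed unit ball in $(\R^4,\omega)$ and let $\lambda_\st$ be the radial primitive of $\omega$. A \emph{Lagrangian disk link} is a union $D\subset B$ of finitely many disjoint, properly embedded Lagrangian disks which are tangent to the radial vector field near $\partial B$. Its boundary is a Legendrian link. We write $\widehat D\subset\R^4$ for the union of $D$ with the cone over its boundary. Such links can be knotted and linked in many ways, and one would like to know whether all of them come from Weinstein handle decompositions.

\begin{definition}[cf.\ \cite{EGL}]
A Lagrangian disk link $D$ is \emph{regular} if the standard Weinstein structure on $\R^4$ is homotopic to one whose Liouville field is tangent to $\widehat D$. The homotopy is required to keep $\omega$ fixed, and to keep the Liouville field fixed outside a compact set.
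\end{definition}

Our first main result is the following.

\begin{theoremletter}\label{thm:A}
Every Lagrangian disk link in $B$ is regular. Moreover, the Weinstein structure can be chosen so that the disks are cocores of $2$-handles.
\end{theoremletter}

Eliashberg, Ganatra and Lazarev \cite{EGL} asked whether every exact Lagrangian in a Weinstein domain is regular. Theorem \ref{thm:A} answers this for disks in the $4$-ball. The case of one disk is a symplectic counterpart of the slice-ribbon conjecture. It is discussed in \cite{CET,Breen} and, as far as we know, it was open. The corresponding statement for Lagrangian concordances is false, by work of Dimitroglou Rizell and Golovko \cite{DRG}.

Our second result reduces the classification of Lagrangian disk links to that of symplectic ones. Let $\Lambda\subset\partial B$ be an oriented Legendrian link and let $K$ be its positive transverse push-off. Denote by $\mathcal L(\Lambda)$ the space of Lagrangian disk links bounded by $\Lambda$. Denote by $\mathcal S(K)$ the space of unions of disjoint symplectic disks which agree near $\partial B$ with a fixed symplectic collar of $K$, specified in Section \ref{sec:model}. The space $\mathcal L(\Lambda)$ is empty unless
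\begin{equation}\label{eq:classical}
\text{every component of $\Lambda$ has $\tb=-1$, and all pairwise linking numbers vanish.}
\end{equation}

\begin{theoremletter}\label{thm:B}
If $\Lambda$ satisfies \eqref{eq:classical}, then $\mathcal L(\Lambda)$ and $\mathcal S(K)$ are weakly homotopy equivalent. In particular, perturbing Lagrangian disks to symplectic ones gives a bijection between Hamiltonian isotopy classes in $\mathcal L(\Lambda)$ and isotopy classes in $\mathcal S(K)$, both taken relative to the boundary.
\end{theoremletter}

For knots, these theorems combine with results of Conway, Etnyre and Tosun \cite{CET} as follows.

\begin{corollaryletter}\label{cor:C}
For an oriented Legendrian knot $\Lambda\subset S^3$, the following are equivalent:
\begin{itemize}
\item[(i)] $\Lambda$ bounds a Lagrangian disk;
\item[(ii)] $\Lambda$ bounds a regular Lagrangian disk;
\item[(iii)] $\tb(\Lambda)=-1$, $\rot(\Lambda)=0$, and $K$ is transversely isotopic to the closure of a quasipositive braid;
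\item[(iv)] contact $(+1)$-surgery on $\Lambda$ is strongly symplectically fillable;
\item[(v)] contact $(+1)$-surgery on $\Lambda$ is Stein fillable.
\end{itemize}
\end{corollaryletter}

The new point is that (i) and (iv) imply (ii) and (v). Section \ref{sec:prior} explains what was known about the other implications.

\subsection{Some perspective}
A closed orientable Lagrangian surface in $\R^4$ is a torus, and all such tori are Lagrangian isotopic \cite{DGI}. C\^ot\'e \cite{Cote} showed that smooth unlinking of monotone tori is governed by the fundamental group, and he proposed studying the local version of the problem, for Lagrangians with prescribed ends. When the end is that of a linear plane, or of a cotangent fiber of an open surface, there are no knots \cite{EP,CDR}. For general Legendrian ends there are. Lagrangian disks can bound nontrivial knots \cite{Cha2}, and one Legendrian knot can bound Lagrangian disks which are topologically but not smoothly isotopic \cite{Hayden}.

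For disks, then, the problem is to describe the knotting and linking that does occur. Our answer is that, once \eqref{eq:classical} holds, Lagrangian disks knot and link exactly as symplectic disks do. These are isotopic to complex curves, so they are described by braids, and their exteriors are Stein.

Perturbing a Lagrangian surface to a symplectic one is an old device \cite{Eli95}. One would expect it to lose the information needed for Hamiltonian isotopy or regularity. We show that for disks it loses none, because the Liouville homotopy class of the exterior does not change.

\subsection{Organization}
Section \ref{sec:prep} collects the results that we quote. Section \ref{sec:ext} compares the exteriors of Lagrangian and symplectic disks. Section \ref{sec:complex} deforms a symplectic surface into a complex curve. Theorem \ref{thm:A} is proved in Section \ref{sec:reg}, and Theorem \ref{thm:B} and Corollary \ref{cor:C} are proved in Section \ref{sec:spaces}. Section \ref{sec:closing} discusses the limits of the method.

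\section{Context and preparatory material}\label{sec:prep}

\subsection{Conventions}
We use complex coordinates $(z,w)$ on $\R^4$ and write $\omega=\sigma_z+\sigma_w$ and $\lambda_\st=\lambda_z+\lambda_w$. The Liouville field of a primitive $\lambda$ of a symplectic form $\Omega$ is defined by $\iota_Z\Omega=\lambda$. The completion of a Liouville domain $M$ is denoted by $\widehat M$. Our reference for Weinstein structures is \cite{CE}.

A compact symplectic manifold is \emph{convex} if it has a primitive whose Liouville field points outward along the boundary. These primitives form a convex set, and the condition is open. By a partition of unity in the parameter, a smooth family of convex manifolds therefore carries a smooth family of such primitives, which may be prescribed at the endpoints. Two convex manifolds are called \emph{equivalent} if, up to symplectomorphism, they are joined by a smooth family of convex manifolds.

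Homotopy groups of spaces of surfaces or embeddings are computed using smooth families over compact manifolds. A condition imposed near $\partial B$ must hold on a single neighborhood for the whole family.

\subsection{Some prior work}\label{sec:prior}
Conway, Etnyre and Tosun \cite{CET} studied the exterior of a Lagrangian disk as a symplectic filling, and proved the equivalences (i)$\Leftrightarrow$(iv) and (ii)$\Leftrightarrow$(v) of Corollary \ref{cor:C}. Mark and Tosun \cite{MT} related fillings of positive contact surgeries to exteriors of symplectic disks. The equivalence (i)$\Leftrightarrow$(iii) can also be assembled from these papers and from \cite{BO,Rud}. The idea of working with exteriors is taken from \cite{CET,MT}, but the proofs of Theorems \ref{thm:A} and \ref{thm:B} do not use their results.

Rudolph \cite{Rud} showed that quasipositive braids bound complex curves. Boileau and Orevkov \cite{BO} used pseudoholomorphic lines to show that symplectic surfaces in the ball with positively transverse boundary are quasipositive. Section \ref{sec:complex} follows their arguments, while keeping track of the symplectic form and of convexity.

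We will use the following standard results.

\begin{theorem}\label{thm:facts}\leavevmode
\begin{itemize}
\item[(a)] \cite[Prop.\ 11.8]{CE} Let $(M_t,\lambda_t)$, $t\in[0,1]$, be a smooth family of Liouville domains with connected boundary. There is a smooth family of diffeomorphisms $f_t\colon\widehat M_0\to\widehat M_t$, with $f_0=\mathrm{id}$, such that $f_t^*\lambda_t-\lambda_0=dh_t$ for functions $h_t$ supported in a fixed compact set.
\item[(b)] \cite[Thm.\ 16.6]{CE} Every Weinstein structure on $B$ is homotopic to the pullback of the standard one by a diffeomorphism.
\item[(c)] The group of compactly supported symplectomorphisms of $\R^4$ is contractible \cite{Gromov}. The group of coorientation-preserving contactomorphisms of the standard $S^3$ is connected \cite{Eli92,EM}.
\item[(d)] \cite{Ben} Every positively transverse link in $S^3$ is transversely isotopic to a closed braid, that is, to a link which avoids $\{z=0\}$ and along which $\lambda_z>0$.
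\item[(e)] \cite{Smale} The group of diffeomorphisms of a disk which are the identity near the boundary is contractible.
\end{itemize}
\end{theorem}

\subsection{Topological lemmas}
Let $X$ be an oriented $4$-ball and $S\subset X$ a properly embedded oriented surface. A \emph{defining function} for $S$ is a smooth map $P\colon X\to\C$ with $|P|<1$ which vanishes exactly on $S$, does so transversally, and induces the normal orientation of $S$. A \emph{boundary function} is a smooth function $\phi_0\colon X\to(-\infty,1]$ for which $\partial X=\phi_0^{-1}(1)$ is a regular level.

\begin{lemma}\label{lem:defining}
Defining functions exist, and any two are homotopic through defining functions.
\end{lemma}

\begin{proof}
The surface $S$ is the transverse zero set of a section of a complex line bundle, and this bundle is trivial on $X$. Let $P,P'$ be two defining functions. Since $GL^+(2,\R)$ retracts onto $\C^*$, we can deform $P'$ near $S$ so that $P'/P$ extends to a smooth map $X\to\C^*$. This map has a logarithm $g$, and $e^{tg}P$ gives the homotopy after rescaling.
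\end{proof}

\begin{lemma}\label{lem:homology}
If $S$ is a union of $n$ disjoint disks, then $H_2(X-S;\R)=0$, and $H_1(X-S;\mathbb Z)$ is freely generated by the $n$ meridians.
\end{lemma}

\begin{proof}
Apply the Mayer--Vietoris sequence to $X-S$ and a tubular neighborhood of $S$. Their intersection is homotopy equivalent to $n$ circles.
\end{proof}

\section{Exteriors of Lagrangian disks}\label{sec:ext}

\subsection{The main result}
Given a boundary function $\phi_0$, a defining function $P$ and a small $\delta>0$, we call
\begin{equation}\label{eq:ext}
M_\delta=\{\phi_0-\delta\log|P|^2\le 1\}\subset X-S
\end{equation}
the \emph{exterior} of $S$. As $\delta\to0$, its complement shrinks to $\partial X\cup S$. For a Lagrangian disk link we use the functions constructed in Section \ref{sec:model}.

\begin{theorem}\label{thm:stein}
The exterior of a Lagrangian disk link is convex and is equivalent to a Weinstein domain.
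\end{theorem}

The proof has three parts. We first show that the exterior of a symplectic surface is convex, and that its equivalence class is a deformation invariant. An explicit computation then shows that convexity survives the passage from a Lagrangian disk to a nearby symplectic disk. Finally, in Section \ref{sec:complex}, we deform to a complex curve, for which the function in \eqref{eq:ext} is strictly plurisubharmonic.

\subsection{Exteriors of symplectic surfaces}

\begin{definition}
A \emph{symplectic pair} $(X,\Omega,S)$ consists of a $4$-ball $X$, a symplectic form $\Omega$, and a properly embedded symplectic surface $S$ transverse to $\partial X$. We require that $\Omega$ have a primitive $\lambda$ whose Liouville field points out of $X$, and which is positive on the oriented boundary of $S$. Such a primitive is called \emph{adapted}. Two pairs are \emph{deformation equivalent} if, up to isomorphism, they are joined by a smooth family of symplectic pairs.
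\end{definition}

Adapted primitives form a convex set, so they too can be chosen smoothly in families.

\begin{lemma}\label{lem:tangent}
A compact family of symplectic pairs has a smooth family of adapted primitives whose Liouville fields are tangent to the surfaces.
\end{lemma}

\begin{proof}
Let $Z$ be the Liouville field of an adapted primitive $\lambda$. Along $S$, write $Z=Z'+Z''$ with $Z'\in TS$ and $Z''\in TS^\Omega$. The field $Z'$ is the Liouville field of $\lambda|_S$. It points outward, because $\lambda>0$ on $\partial S$.

Choose a function $h$ which vanishes on $S$ and satisfies $dh=-\iota_{Z''}\Omega$ along $S$. Put $r=|P|$. Let $\chi(r)\in[0,1]$ be equal to $1$ near $0$ and supported in $r\le\epsilon$, with $|r\chi'(r)|\le\epsilon$. The primitive $\lambda+d(\chi h)$ has the same restriction to $S$ as $\lambda$, and its Liouville field along $S$ is $Z'$. Since $h=O(r)$, on the support of $\chi$ this field is within $O(\epsilon)$ of a convex combination of the values of $Z$ and $Z'$ at a nearby point of $S$. For small $\epsilon$ it therefore points out of $X$. All choices can be made smoothly in the family.
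\end{proof}

\begin{proposition}\label{prop:convex}
Consider a compact family of symplectic pairs, with smoothly varying boundary functions and defining functions. For all sufficiently small $\delta$, the exteriors $(M_\delta,\Omega)$ have smooth boundary and are convex. Consequently, the equivalence class of the exterior depends only on the deformation class of the pair.
\end{proposition}

\begin{proof}
All constants below are uniform in the family. Choose $\lambda$ and $Z$ as in Lemma \ref{lem:tangent}. Put $r=|P|$, and define $Y$ on $X-S$ by $\iota_Y\Omega=-d\arg P$. There are constants $C,c_0>0$ such that
\[
|Z\log r|\le C,\qquad |Y\phi_0|\le C/r,\qquad -Y\log r\ge c_0/r^2-C .
\]
The first inequality holds because $Z$ is tangent to $S$. For the third, note that $-Y\log r=b/r^2$, where
\[
d\operatorname{Re}P\wedge d\operatorname{Im}P\wedge\Omega=b\,\Omega^2/2,
\]
and that $b>0$ along the symplectic surface $S$.

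Choose $a,a'>0$ such that $Z\phi_0\ge a$ on $\{\phi_0\ge1-a'\}$. Then choose $c\in(0,1]$ with $cC^2/8c_0\le a/2$. The primitive $\lambda-c\delta\,d\arg P$ has Liouville field $Z+c\delta Y$. Writing $\phi=\phi_0-2\delta\log r$ and $u=\delta/r$, we find
\begin{equation}\label{eq:estimate}
d\phi(Z+c\delta Y)\ \ge\ Z\phi_0+c\,(2c_0u^2-Cu)-2C\delta-2C\delta^2 .
\end{equation}

Consider a point where $\phi=1$. If $\phi_0\ge1-a'$, the right side of \eqref{eq:estimate} is at least $a/2-O(\delta)$. Otherwise $r\le e^{-a'/2\delta}$, so $u\ge\delta e^{a'/2\delta}$, which tends to infinity as $\delta\to0$. In both cases \eqref{eq:estimate} is positive for small $\delta$. Hence $\{\phi=1\}$ is a regular level and $M_\delta$ is convex.

The last assertion follows from Lemma \ref{lem:defining} and the convexity of the set of boundary functions.
\end{proof}

\subsection{From Lagrangian to symplectic disks}\label{sec:model}
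We now construct a model for a neighborhood of $\partial B\cup D$ which depends only on $\Lambda$. Assume that $\Lambda$ satisfies \eqref{eq:classical}.

Let $p,q$ be coordinates in $\C=\R^2$, and write $\cdot$ for the real inner product. Consider
\[
H=\{|p|\le1,\ |q|\le r_0\},\qquad \lambda=2p\cdot dq+q\cdot dp,\qquad Z=2p\,\partial_p-q\,\partial_q .
\]
On $\{|p|=1\}$, put $p=e^{i\theta}$ and $q=(x+iy)p$. Then $\lambda=2dx-y\,d\theta$, the standard contact form on the $1$-jet space of the circle. For small $r_0$, the Legendrian neighborhood theorem identifies $\{|p|=1\}\subset H$ with a neighborhood of any component of $\Lambda$, matching the contact forms and the orientations of the circles. The Liouville flows extend this identification to collars.

Gluing one copy of $H$ for each component to a collar of $\partial B$, we obtain a manifold $V$ with a Liouville form $\lambda$, equal to $\lambda_\st$ near $\partial B$. We write $\omega=d\lambda$. The disks $\{q=0\}$ form a Lagrangian $S_0\subset V$ bounded by $\Lambda$. The function $\phi_0=|p|^2$ extends over the collar with $Z\phi_0=4\phi_0$.

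The function $\bar q$ extends to a function $P_0\colon V\to\C$ which vanishes only on $S_0$ and satisfies $|P_0|<1/2$. Indeed, the framing given by constant $q$ differs from the contact framing by one twist. It is the Seifert framing when $\tb=-1$, as one sees from the example of a linear disk. Since the linking numbers vanish, $\arg\bar q$ extends over $S^3-\Lambda$.

For small $\eta\ge0$, put
\[
q'=q+i\eta p,\qquad S_\eta=\{q'=0\}.
\]
Using a fixed cutoff in $|q|$, deform $P_0$ to functions $P_\eta$ which equal $\overline{q'}$ on $\{|q|\le r_0/2\}$ and vanish only on $S_\eta$. In the coordinates $(p,q')$ we have
\begin{equation}\label{eq:shear}
\lambda=2p\cdot dq'+q'\cdot dp+\eta\, ip\cdot dp,\qquad
\omega=dp_1\wedge dq_1'+dp_2\wedge dq_2'+2\eta\,dp_1\wedge dp_2 .
\end{equation}
So for $\eta>0$ the disks $S_\eta$ are symplectic, and $P_\eta$ induces their normal orientation. Their boundary $\{x=0,\ y=-\eta\}$ is the positive transverse push-off of $\Lambda$. The germ of $S_\eta$ along $\partial B$, for one fixed small $\eta>0$, is the collar used in the definition of $\mathcal S(K)$.

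For $\tau=(\eta,\delta)$, define
\[
\phi_\tau=\phi_0-\delta\log|P_\eta|^2,\qquad
\lambda_\tau=\lambda-3\eta\delta\,d\arg P_\eta,\qquad
U_\tau=\{\phi_\tau\ge1\}\cup S_\eta .
\]
Let $Z_\tau$ be the Liouville field of $\lambda_\tau$. As $\delta\to0$, the sets $U_\tau$ form a decreasing basis of compact neighborhoods of $\partial B\cup S_\eta$ in $V$. The next lemma is the key computation. It holds up to and including $\eta=0$, and it requires no relation between $\eta$ and $\delta$.

\begin{lemma}\label{lem:key}
There are $\eta_0,\delta_0>0$ such that $d\phi_\tau(Z_\tau)>0$ on $U_\tau-S_\eta$ for all $\tau$ in $\mathcal T=[0,\eta_0]\times(0,\delta_0]$.
\end{lemma}

\begin{proof}
Outside $\{|q|\le r_0/2\}$, the function $|P_\eta|$ is bounded below. In that part of $U_\tau$ we therefore have $\phi_0\ge1-O(\delta)$ and $d\phi_\tau(Z_\tau)=4\phi_0+O(\delta)>0$.

On $\{|q|\le r_0/2\}$, use the coordinates $(p,q')$. By \eqref{eq:shear}, a vector $(\xi_p,\xi_{q'})$ is $\omega$-dual to the form
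\[
\xi_p\cdot dq'+(2\eta\, i\xi_p-\xi_{q'})\cdot dp .
\]
We also have $-d\arg P_\eta=iq'\cdot dq'/|q'|^2$. Hence the components of $Z_\tau$ are
\[
Z_p=2p+3\eta\delta\,\frac{iq'}{|q'|^2},\qquad
Z_{q'}=-q'+3\eta\,ip-6\eta^2\delta\,\frac{q'}{|q'|^2}.
\]
Put $v=\eta\delta\,iq'/|q'|^2$. Since $\phi_\tau=|p|^2-\delta\log|q'|^2$ and $q'\cdot ip=-p\cdot iq'$, we obtain
\[
\tfrac12\,d\phi_\tau(Z_\tau)=2|p|^2+6\,p\cdot v+6|v|^2+\delta
=\tfrac12|p|^2+\tfrac32|p+2v|^2+\delta>0. \qedhere
\]
\end{proof}

Thus the $U_\tau$, $\tau\in\mathcal T$, form a smooth family of symplectic cobordisms. The outer boundary of each is $\partial B$. The inner boundary $\partial_-U_\tau=\{\phi_\tau=1\}$ is of contact type, and $Z_\tau$ points into $U_\tau$ along it.

Now let $D$ be a Lagrangian disk link with boundary $\Lambda$, oriented in any way. After shrinking $V$, the Lagrangian neighborhood theorem gives a symplectic embedding $V\subset B$ which is the identity near $\partial B$ and identifies $S_0$ with $D$.

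The form $\lambda-\lambda_\st$ is closed on $V$ and vanishes near $\partial B$, and $H^1(V,\partial B;\R)=0$. After shrinking $V$ again, $\lambda$ therefore extends to a primitive of $\omega$ on $B$. Extend $\phi_0$ to a boundary function. By Lemma \ref{lem:homology}, the $P_\eta$ extend to $B$ without new zeros and with $|P_\eta|<1$. Decrease $\delta_0$ so that $\phi_\tau<1$ outside $V$, and put $M_\tau=\{\phi_\tau\le1\}\subset B$. The exterior of $D$ is $M_{(0,\delta_0)}$.

\begin{proposition}\label{prop:compare}
The exterior of $D$ is convex. It is equivalent to the exterior of the symplectic pair $(B,\omega,S_{\eta_0})$.
\end{proposition}

\begin{proof}
The primitive $\lambda$ is adapted to $S_{\eta_0}$ by \eqref{eq:shear}. By Lemma \ref{lem:key}, the $(M_\tau,\lambda_\tau)$, $\tau\in\mathcal T$, form a smooth family of Liouville domains. For $\tau=(\eta_0,\delta)$ with $\delta$ small, $M_\tau$ is the exterior of $S_{\eta_0}$.
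\end{proof}

\section{Deformation to a complex curve}\label{sec:complex}

The goal of this section is the following version of the theorems of Boileau--Orevkov and Rudolph.

\begin{proposition}\label{prop:complex}
Every symplectic pair $(B,\omega,S)$ is deformation equivalent to a pair $(B,\omega,S')$ in which $S'$ has a holomorphic defining function.
\end{proposition}

\subsection{Positive surfaces}
Let $\Delta\subset\C$ be a closed disk. A \emph{positive surface} over $\Delta$ is an oriented embedded surface $\Sigma\subset\C^2$ on which $z$ is a proper map to a neighborhood of $\Delta$, and which satisfies:
\begin{itemize}
\item $\sigma_z\ge0$ on $\Sigma$, with strict inequality over $\partial\Delta$;
\item $\sigma_w>0$ on $\Sigma$ at every point where $\sigma_z$ vanishes on $\Sigma$.
\end{itemize}

When $\Delta$ is the unit disk, put
\[
\Sigma^\epsilon=\{(z,\epsilon w):(z,w)\in\Sigma\}\cap B .
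\]
By compactness, $\sigma_z+\epsilon^2\sigma_w>0$ on $\Sigma$ over $\Delta$ for small $\epsilon$. The boundary of $\Sigma^\epsilon$ is $C^1$-close to a positive cover of the unit circle in $\{w=0\}$. Hence $(B,\omega,\Sigma^\epsilon)$ is a symplectic pair for all small $\epsilon$, uniformly in compact families of positive surfaces.

\begin{lemma}\label{lem:braid}
Every symplectic pair $(B,\omega,S)$ is deformation equivalent to $(B,\omega,\Sigma^\epsilon)$ for a positive surface $\Sigma$ with the following property. The map $z|_\Sigma$ has finitely many critical points, and near each of them $\Sigma$ is a graph $z=z_0+g(w-w_0)$ with
\begin{equation}\label{eq:branch}
g(w)=A\big((A'w)^m\big)+O(|w|^{m+1}),\qquad A,A'\in GL^+(2,\R),\quad m\ge2 .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: braiding the end.}
Complete $B$ using a primitive from Lemma \ref{lem:tangent}, and extend $S$ by the Liouville flow. By Theorem \ref{thm:facts}(a), we obtain a symplectic surface $\widehat S\subset(\C^2,\omega)$ which, outside a compact set, is the cone over a positively transverse link. The original pair is deformation equivalent to the intersection of $(\C^2,\omega,\widehat S)$ with a large ball.

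A transverse isotopy of the link is induced by a Hamiltonian isotopy of $\C^2$ which is homogeneous at infinity. By Theorem \ref{thm:facts}(d), we may thus assume that the link is a closed braid. Multiplying $w$ by $s\in(0,1]$ keeps the braid transverse, since
\[
\lambda_z+s^2\lambda_w=(1-s^2)\lambda_z+s^2\lambda_\st>0 .
\]
So we may also assume that, over $\{|z|\ge R_0\}$, the surface $\widehat S$ is conical and is locally a union of graphs over the $z$-plane with very small slope.

\emph{Step 2: a fibration.}
Choose an $\omega$-tame almost complex structure $J$ on $\{|z|\le2R_0\}\times\C$ such that:
\begin{itemize}
\item $\widehat S$ is $J$-holomorphic;
\item the vertical lines are $J$-holomorphic for $|z|\ge R_0$;
\item $J$ is standard for large $|w|$.
\end{itemize}
This is possible because the slope is small, and because the tame structures preserving a given symplectic plane form a contractible space.

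Compactify the vertical lines to spheres. Then $J$ extends, and it is tamed by a product form. The $J$-spheres in the vertical class are confined by the vertical spheres over $|z|\ge R_0$, by positivity of intersections. They cannot bubble, since their class generates the second homology. They therefore form a smooth foliation \cite{Gromov}, \cite[Ch.\ 9]{MS}.

Each leaf meets $\{w=\infty\}$ once, transversally. Projection along the leaves thus gives a submersion $\pi$ which equals $z$ on $\{w=\infty\}$ and on $\{|z|\ge R_0\}$. Since $\pi$ is smooth at $w=\infty$, the difference $\pi-z$ and its Euclidean first derivatives are $O(1/|w|)$. Cut off this difference at a very large value of $|w|$. We obtain a fibration $\pi\colon\C^2\to\C$ with $\omega$-symplectic fibers, equal to $z$ outside a compact set.

By Theorem \ref{thm:facts}(e), there is a compactly supported diffeomorphism $\Psi$ of $\C^2$ with $\pi\circ\Psi=z$. Put $\Sigma=\Psi^{-1}(\widehat S)$. The surface $\widehat S$ and the leaves that it meets are $J$-holomorphic, so $\Sigma$ is positive over every large disk.

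At a critical point of $z|_\Sigma$, the surface is a graph $z=z_0+g(w-w_0)$. The map $g$ satisfies $dg\circ j_1=j_2\circ dg$. Here $j_1$ and $j_2$ are the smoothly varying complex structures which $J$ induces on the tangent planes of $\widehat S$ and on the normal planes of the leaves. No component of $\widehat S$ lies in a leaf, so by unique continuation $g$ vanishes to finite order. Its leading Taylor term is holomorphic for $j_1(0)$ and $j_2(0)$. This gives \eqref{eq:branch}, and it shows that the critical points are isolated.

\emph{Step 3: deforming the form.}
Let $B_R$ be a large ball containing the support of $\Psi$ in its interior. Our pair is deformation equivalent to $(B_R,\Psi^*\omega,\Sigma)$. For a large constant $k$, consider the two paths
\[
\Psi^*\omega+s\sigma_z\quad(0\le s\le k),\qquad\quad
(1-s)\Psi^*\omega+s\omega+k\sigma_z\quad(0\le s\le1).
\]
Both $\Psi^*\omega$ and $\omega$ are positive on the vertical lines. Hence all these forms are symplectic when $k$ is large. They are positive on $\Sigma$ when $k$ is large, because $\Sigma$ is a positive surface on which $\Psi^*\omega>0$.

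Near $\partial B_R$, the evident primitives have the form $\lambda_\st+s'\lambda_z$ with $s'\ge0$. Their Liouville field is radial, and they are positive on the boundary braid. So the two paths are deformations of symplectic pairs.

Finally, enlarge $B_R$ through ellipsoids to $\{|z|^2+|w|^2/(1+k)\le R^2\}$. The surface is conical in the region swept out, so this is again a deformation of pairs. The map
\[
(z,w)\mapsto\Big(\frac zR,\ \frac{w}{R\sqrt{1+k}}\Big)
\]
takes the last ellipsoid to $B$, and takes $\omega+k\sigma_z$ to a constant multiple of $\omega$. It takes $\Sigma$ to a surface of the required form, with $\epsilon=(1+k)^{-1/2}$.
\end{proof}

\subsection{Holomorphic approximation}

\begin{lemma}\label{lem:approx}
A surface $\Sigma$ as in Lemma \ref{lem:braid} is joined, through positive surfaces over the unit disk, to the transverse zero set of a holomorphic function.
\end{lemma}

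\begin{proof}
We first make $\Sigma$ complex near each critical point. Cut off the error term in \eqref{eq:branch} on a small disk. The Jacobian of the leading term is at least $c|w|^{2m-2}$ for some $c>0$, and the cutoff changes the Jacobian by $O(|w|^{2m-1})$. So positivity is preserved.

Next, join $(A,A')$ to the identity in $GL^+(2,\R)^2$. This gives homogeneous maps $g_s$ from the leading term to $w^m$. On a smaller disk, deform $g$ to $g_{s(|w|)}(w)$, where $s(r)=1$ near $r=0$, $s(r)=0$ near the edge of the disk, and $|rs'(r)|$ is small. The Jacobian again stays positive away from the origin.

The other sheets over each critical value are graphs over the $z$-plane, and we deform them to be constant near that value. Now $\Sigma$ is the zero set of a monic polynomial $P(z,\cdot)$ in $w$. Its coefficients are smooth in $z$ and holomorphic near the critical values.

Choose disjoint small closed disks around the critical values, near which the coefficients are holomorphic. Join them by arcs to form a compact contractible set $T$ in the open unit disk. If there are no critical values, let $T$ be a point. By Mergelyan's theorem, the coefficients of $P$ can be approximated uniformly on $T$ by polynomials in $z$. Let $\widetilde P$ be the resulting polynomial, and put $P_s=(1-s)P+s\widetilde P$.

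If the approximation is close enough, then $P_s(z,\cdot)$ has simple roots for all $z\in T$ outside the concentric disks of half the radius. By the Cauchy estimates, $\{P_s=0\}$ is also a smooth complex curve over the interiors of the chosen disks. So there is a closed disk $\Delta'$, with real-analytic boundary and containing $T$ in its interior, over which $\{P_s=0\}$ is a positive surface for every $s$.

Choose an isotopy of embeddings of the unit disk from the identity to a Riemann map onto $\Delta'$, whose images all contain the critical values in their interiors. Pulling back $\Sigma$ gives a path of positive surfaces. Continue this path by the pullbacks of $\{P_s=0\}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:complex}]
Combine Lemmas \ref{lem:braid} and \ref{lem:approx}, using one small $\epsilon$ for the whole path. Rescale the final holomorphic function to have modulus less than $1$ on $B$.
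\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stein}]
By Propositions \ref{prop:compare}, \ref{prop:complex} and \ref{prop:convex}, the exterior of $D$ is equivalent to the exterior of a complex curve in $(B,\omega)$. For the latter, take $P$ holomorphic and $\phi_0=|z|^2+|w|^2$.

The function $\log|P|^2$ is pluriharmonic on the complement of the curve. So $\phi_0-\delta\log|P|^2$ is a K\"ahler potential for a constant multiple of $\omega$ there. By Proposition \ref{prop:convex}, $M_\delta$ is a compact regular sublevel set of this potential, and hence a Stein domain. A small perturbation of the potential to a Morse function makes it Weinstein.
\end{proof}

\section{Regularity}\label{sec:reg}

We need one consequence of Theorem \ref{thm:facts}.

\begin{lemma}\label{lem:unique}
Let $(\lambda_1,\phi_1)$ be a Weinstein structure on $B$ with $d\lambda_1=\omega$ and with $\lambda_1=\lambda_\st$ near $\partial B$. Its completion is homotopic to the standard structure on $\R^4$, through Weinstein structures with symplectic form $\omega$ and with Liouville form $\lambda_\st$ outside a compact set.
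\end{lemma}

\begin{proof}
Complete the homotopy given by Theorem \ref{thm:facts}(b), and pull it back by the diffeomorphisms of Theorem \ref{thm:facts}(a). This gives a homotopy of the required kind. It ends at the pullback of the standard structure by a symplectomorphism $f$ of $\R^4$ which preserves $\lambda_\st$ outside a compact set.

Near infinity, $f$ is the lift of a coorientation-preserving contactomorphism of $S^3$. By Theorem \ref{thm:facts}(c), this contactomorphism is isotopic to the identity. Cutting off the corresponding homogeneous Hamiltonians, we deform $f$ to a compactly supported symplectomorphism. By Theorem \ref{thm:facts}(c) again, we deform it further to the identity. Pulling back the standard structure along this path finishes the homotopy.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Take $\tau=(0,\delta_0)$ in Section \ref{sec:model}, and write $B=M\cup U$ with $M=M_\tau$ and $U=U_\tau$. Here $\lambda_\tau=\lambda$ is a primitive on all of $B$, and its Liouville field $Z$ is tangent to $D$.

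By Theorems \ref{thm:stein} and \ref{thm:facts}(a), there is a compactly supported function $h$ on $\widehat M$ such that $\lambda+dh$ is the Liouville form of a Weinstein structure of finite type. Let $\Phi_T$ be the flow of $Z$ on $\widehat M$. The form
\[
e^{-T}\Phi_T^*(\lambda+dh)=\lambda+d\big(e^{-T}h\circ\Phi_T\big)
\]
has the same property. For large $T$, the function $h\circ\Phi_T$ is supported in the interior of $M$. So we may assume that $h$ is supported there. Then $\lambda_1=\lambda+dh$ is a primitive of $\omega$ on $B$. It equals $\lambda$ on $U$, and its Liouville field is gradient-like for a Morse function on $M$.

On $U$, consider $\phi_0-\delta_0\log(|P_0|^2+\kappa)$ for a constant $\kappa>0$. On $\{|q|\le r_0/2\}$, its derivative along $Z$ is
\[
4|p|^2+\frac{2\delta_0|q|^2}{|q|^2+\kappa}.
\]
On the rest of $U$ this derivative is positive, as in the proof of Lemma \ref{lem:key}. So $Z$ is gradient-like on $U$. It has one zero of index $2$ at the center of each disk, whose unstable manifold is that disk, and there are no trajectories between the zeros. In other words, $U$ is an elementary Weinstein cobordism consisting of $2$-handles with cocores $D$.

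By moving level sets along the flow, we can make the two Lyapunov functions constant on $\partial M$ and $\partial B$, and make them fit together. We obtain a Weinstein structure on $B$ whose Liouville form is $\lambda_\st$ near $\partial B$, and in which the components of $D$ are cocores. Lemma \ref{lem:unique} provides the homotopy to the standard structure.
\end{proof}

\section{Spaces of Lagrangian and symplectic disks}\label{sec:spaces}

Fix $\Lambda$ satisfying \eqref{eq:classical}. Recall that the model $V$ and the cobordisms $U_\tau$, $\tau\in\mathcal T$, exist whether or not $\Lambda$ bounds any disks. Let $\mathcal E_\tau$ be the space of symplectic embeddings $U_\tau\to B$ which are the identity near $\partial B$, and put $\mathcal E=\bigcup_\tau\{\tau\}\times\mathcal E_\tau$.

\subsection{A lifting property}

\begin{lemma}\label{lem:lift}
The projection $\mathcal E\to\mathcal T$ has the homotopy lifting property for smooth families over compact manifolds.
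\end{lemma}

\begin{proof}
Let $\tau(s)$, $s\in[0,1]$, be a path in $\mathcal T$, and let $e\in\mathcal E_{\tau(0)}$. We construct a lift starting at $e$. Every step can be carried out smoothly in an additional compact parameter.

Let $M$ be the closure of the complement of the image of $e$. It is homotopy equivalent to the complement of a smooth disk link in $B$. By Lemma \ref{lem:homology},
\[
H^2(M,\partial M;\R)\cong H_2(M;\R)=0 .
\]
Hence the primitive $e_*\lambda_{\tau(0)}$, given along $\partial M$, extends to a primitive of $\omega$ on $M$. By Lemma \ref{lem:key}, this makes $M$ a Liouville domain.

Let $\alpha_s$ be the contact form induced by $\lambda_{\tau(s)}$ on $\partial_-U_{\tau(s)}$, and identify $\partial_-U_{\tau(0)}$ with $\partial M$. Gray's theorem gives diffeomorphisms $\psi_s\colon\partial M\to\partial_-U_{\tau(s)}$ with $\psi_s^*\alpha_s=e^{g_s}\alpha_0$, where $\psi_0=\mathrm{id}$ and $g_0=0$. Let $M_s\subset\widehat M$ be the domain bounded by the graph of $g_s$ in the symplectization of $\partial M$. Its boundary is strictly contactomorphic to $\partial_-U_{\tau(s)}$. Gluing along Liouville collars gives a smooth family of symplectic manifolds
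\[
B_s=M_s\cup U_{\tau(s)},\qquad B_0=B,
\]
all identified with $B$ near their boundaries.

Since $H^2(B,\partial B;\R)=0$, Moser's argument gives symplectomorphisms $B_s\to B$ which start at the identity and are the identity near the boundary. Their restrictions to $U_{\tau(s)}$ form the desired lift.
\end{proof}

Since $\mathcal T$ is contractible, each inclusion $\mathcal E_\tau\subset\mathcal E$ is a weak homotopy equivalence. For $\delta'<\delta$, the restriction map $\mathcal E_{(\eta,\delta)}\to\mathcal E_{(\eta,\delta')}$ is homotopic in $\mathcal E$ to the inclusion. It is therefore a weak homotopy equivalence as well.

\subsection{Proofs of Theorem \ref{thm:B} and Corollary \ref{cor:C}}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $\mathcal G_\eta$ be the direct limit of the spaces $\mathcal E_{(\eta,\delta)}$ as $\delta\to0$. It consists of germs of symplectic embeddings along $\partial B\cup S_\eta$. By the preceding paragraph, the $\mathcal G_\eta$ are weakly homotopy equivalent for all $\eta\in[0,\eta_0]$. It remains to show that the maps $e\mapsto e(S_\eta)$ give weak homotopy equivalences
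\[
\mathcal G_0\to\mathcal L(\Lambda),\qquad \mathcal G_\eta\to\mathcal S(K)\quad(\eta>0).
\]
For this, we check that the choices involved in lifting a family of links are unobstructed and weakly contractible.

For a Lagrangian disk link, one first chooses a parametrization by $S_0$ which is the identity near the boundary. This choice is contractible by Theorem \ref{thm:facts}(e). One then extends it to a symplectic germ. This choice is contractible by the parametric Lagrangian neighborhood theorem.

For a symplectic disk link, each disk has the same area as the corresponding disk of $S_\eta$, by Stokes' theorem. So area-preserving parametrizations which are the identity near the boundary exist, and they form a contractible space by Theorem \ref{thm:facts}(e) and Moser's argument. The identification of symplectic normal bundles near the boundary extends over each disk, since in both cases the framing which extends is the Seifert framing. The space of extensions is weakly contractible because $\pi_j(Sp(2,\R))=0$ for $j\ge2$. The parametric symplectic neighborhood theorem then gives the germ.

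Finally, a path in $\mathcal L(\Lambda)$ is induced by a Hamiltonian isotopy supported away from $\partial B$, since $H^1(D,\partial D;\R)=0$. An embedding of a neighborhood of $\partial B\cup S_0$ restricts to an element of $\mathcal E_\tau$ for all small $\tau$. So the bijection on components takes a Lagrangian link to its symplectic perturbation.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
Theorem \ref{thm:A} gives (i)$\Leftrightarrow$(ii). The equivalences (i)$\Leftrightarrow$(iv) and (ii)$\Leftrightarrow$(v) are proved in \cite{CET}.

Assume (i). Then $\tb=-1$ and $\rot=0$ by \cite{Cha1}, and $K$ bounds a symplectic disk. By Lemmas \ref{lem:braid} and \ref{lem:approx} and Theorem \ref{thm:facts}(c), $K$ is transversely isotopic to the boundary braid of a complex curve which is a branched cover of the unit disk. Such a braid is quasipositive \cite{Rud}. This gives (iii).

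Assume (iii), with a quasipositive braid on $n$ strands which is a product of $l$ conjugates of positive generators. Its self-linking number is $l-n=\tb-\rot=-1$. By \cite{Rud}, it bounds a positive surface $\Sigma$ of Euler characteristic $n-l=1$. Since the boundary is connected, $\Sigma$ is a disk. Apply Step 1 of the proof of Lemma \ref{lem:braid} to $\Sigma^\epsilon$, with a transverse isotopy to $K$ in place of the braiding, and rescale. This gives a symplectic disk in $B$ with boundary $K$.

Along $K$, the tangent planes of this disk and of $S_\eta$ are each spanned by $TK$ and an outward vector. Convex combinations of the two outward vectors also span symplectic planes with $TK$. So a cutoff as in Lemma \ref{lem:tangent} makes the disk agree with $S_\eta$ near $\partial B$. Hence $\mathcal S(K)$ is nonempty, and Theorem \ref{thm:B} gives (i).
\end{proof}

\section{Closing remarks}\label{sec:closing}

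\subsection{The role of disks}
Our results do not settle the regularity question for Lagrangian fillings of positive genus. Proposition \ref{prop:complex} applies to their symplectic perturbations, whose exteriors are therefore equivalent to Stein domains. What fails is the model of Section \ref{sec:model}. A disk has a neighborhood in which the Liouville field contracts the normal directions, and we have no substitute for this in positive genus.

\subsection{Other ambient manifolds}
The computation in Lemma \ref{lem:key} is local. The ball enters through Lemmas \ref{lem:defining}, \ref{lem:homology} and \ref{lem:unique}, and above all through the foliation in Lemma \ref{lem:braid}. Fillings of planar contact manifolds carry similar foliations, and they are a natural next case.

\subsection{Decomposability}
Breen \cite{Breen} showed that regularly slice knots are once-stably decomposably slice. By Theorem \ref{thm:A}, this now holds for every Legendrian knot which bounds a Lagrangian disk. We do not know whether every Lagrangian disk is itself Hamiltonian isotopic to a decomposable one.

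\end{document}
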